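\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\bb#1{\mathbb{#1}}
\def\scr#1{\mathscr{#1}}
\def\geq{\geqslant}
\def\leq{\leqslant}
\newcommand\ee{\varepsilon}
\newcommand\one{\mathbf 1}
\newcommand\ii{\mathrm i}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Gogolin's law on a strip]{Conditioned random walks and Anderson localization: Gogolin's law on a strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the tail of the disorder-averaged density of a localized quantum particle.
We consider the Anderson model on the line or on a strip of any width, with a bounded and compactly supported single-site density.
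At every energy where the density of states is positive, we prove that the mean particle density at distance $n$ is equivalent to $c\,n^{-3/2}e^{-\kappa n}$.
This law was predicted for weak disorder by Gogolin, Mel'nikov and Rashba, and for thick wires by Efetov and Larkin. It is proved here for every strength of the disorder.
We identify $\kappa$, which is strictly smaller than every positive Lyapunov exponent, and deduce the exact rate of dynamical localization in expectation.
The proof turns the logarithm of an eigenfunction into a dual random walk plus a term that depends on the future, and approximates this term with finitely many steps, following an idea of Grama, Quint and Xiao.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

\subsection{Notation and background}
Fix an integer $W\geq1$ and consider the strip $\bb S=\bb Z\times\{1,\ldots,W\}$. The case $W=1$ is the line. A function $\psi$ on $\bb S$ is viewed as a sequence of columns $\psi(k)$, $k\in\bb Z$. Let $(V(b))_{b\in\bb S}$ be independent random variables with a common density $\rho$. \emph{In the whole paper, $\rho$ is bounded and has compact support.} We choose a version of $\rho$ that vanishes outside the support of the law. The Anderson model is the operator on $\ell^2(\bb S)$ given by
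\begin{align*}
(H\psi)(k)=\psi(k+1)+\psi(k-1)+(A+V_k)\psi(k),
\end{align*}
where $A$ is the adjacency matrix of the path $\{1,\ldots,W\}$ and $V_k$ is the diagonal matrix with entries $V(k,i)$. Probability and expectation are denoted by $\bb P$ and $\bb E$, and $\Sigma$ is the almost sure spectrum of $H$. The letter $c$ stands for positive constants that may vary.

For $E\in\bb R$, the equation $H\psi=E\psi$ reads $\Psi_k=g_k\Psi_{k-1}$, where $\Psi_k=(\psi(k+1),\psi(k))$ are the Cauchy data of $\psi$ and
\begin{align}\label{transfer}
g_k=\begin{pmatrix}E-A-V_k&-I\\ I&0\end{pmatrix}\in\bb G:=\mathrm{Sp}(2W,\bb R).
\end{align}
These matrices are independent, with a common law $\mu=\mu_E$. For $g\in\bb G$, let $s_1(g)\geq\ldots\geq s_W(g)\geq1$ be its $W$ largest singular values. The smallest positive Lyapunov exponent is
\begin{align*}
\gamma(E)=\lim_{n\to\infty}\frac1n\bb E\log s_W(g_n\cdots g_1)>0 .
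\end{align*}

Almost surely, the spectrum of $H$ is pure point \cite{KS80,KLS90} and simple \cite{JL06}. Sums over $\psi$ will run over a real orthonormal basis of eigenfunctions, with eigenvalues $E_\psi$. By Wiener's theorem, for $a,b\in\bb S$ and any Borel set $I$,
\begin{align}\label{wiener}
\lim_{T\to\infty}\frac1T\int_0^T\bb E\big|\langle\delta_a,e^{-\ii tH}\one_I(H)\delta_b\rangle\big|^2dt
=\bb E\sum_{\psi:\,E_\psi\in I}\psi(a)^2\psi(b)^2 .
\end{align}
This is the mean density at $a$, after a long time, of a particle that starts at $b$ and has energy in $I$.

We now resolve \eqref{wiener} in energy. For each $E$, almost surely, there is a unique $\phi_b\in\ell^2(\bb S)$ with $\phi_b(b)=1$ and $(H-E)\phi_b=0$ outside $b$. It does not depend on $V(b)$. It is an eigenfunction exactly when $V(b)$ equals
\begin{align*}
v_b=E-\sum_{b'\sim b}\phi_b(b'),
\end{align*}
where the sum is over the neighbours of $b$. For every Borel function $\Theta\geq0$ on $\bb R\times\ell^2(\bb S)$ that is even in its second variable,
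\begin{align}\label{averaging}
\bb E\sum_\psi\psi(b)^2\,\Theta(E_\psi,\psi)
=\int_{\bb R}\bb E\Big[\rho(v_b)\,\Theta\Big(E,\frac{\phi_b}{\|\phi_b\|}\Big)\Big]dE .
\end{align}
These standard facts are checked in Subsection \ref{sec-weyl}. Fix two rows $i,j$ and an exponent $q>1$. With $a=(0,j)$ and $b=(n,i)$, set
\begin{align}\label{def-p}
\mathcal N_i(E)=\bb E\,\rho(v_b),\qquad
p_{n,q}^{i,j}(E)=\bb E\Big[\rho(v_b)\frac{|\phi_b(a)|^q}{\|\phi_b\|^q}\Big].
\end{align}
By \eqref{averaging}, $\mathcal N_i$ is the density of states in row $i$, and
\begin{align*}
p_{n,q}^{i,j}(E)\,dE=\bb E\sum_\psi|\psi(a)|^q\,\psi(b)^2\,\delta_{E_\psi}(dE).
\end{align*}
In particular, \eqref{wiener} equals $\int_Ip_{n,2}^{i,j}(E)dE$.

Using Berezinskii's diagram technique \cite{Ber74}, Gogolin, Mel'nikov and Rashba \cite{GMR75} and Gogolin \cite{Gog76} computed this profile on the line in the limit of weak disorder. For its tail they found
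\begin{align}\label{gogolin}
p_{n,2}(E)\approx c\,n^{-3/2}e^{-\gamma(E)n/2}.
\end{align}
The rate is one quarter of the rate $2\gamma(E)$ at which the square of an individual eigenfunction decays. Efetov and Larkin \cite{EL83} obtained a law of the same form for thick wires from the supersymmetric $\sigma$-model. These derivations are not rigorous, and they concern limiting regimes. Our aim is to prove the law for the operator $H$ itself.

\subsection{Statement of the main results}
We first identify the exponential rate.

\begin{proposition}\label{Prop-rate}
For every $E\in\bb R$, the limit
\begin{align}\label{def-kappa}
\kappa(E)=-\lim_{n\to\infty}\frac1n\log\bb E\big[s_W(g_n\cdots g_1)^{-1}\big]
\end{align}
exists, and it is a continuous function of $E$. If $\mathcal N_i(E)>0$ for some $i$, then $0<\kappa(E)<\gamma(E)$.
\end{proposition}

The main result of the paper is the following.

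\begin{theorem}\label{Thm-main}
Assume that $\rho$ is bounded with compact support. Let $W\geq1$, $1\leq i,j\leq W$ and $q>1$. Then, for every $E\in\bb R$ with $\mathcal N_i(E)>0$, the limit
\begin{align*}
\lim_{n\to\infty}n^{3/2}e^{\kappa(E)n}\,p_{n,q}^{i,j}(E)
\end{align*}
exists and belongs to $(0,\infty)$.
\end{theorem}

The condition on $E$ cannot be weakened, since $p_{n,q}^{i,j}\leq\mathcal N_i$. The power $3/2$ does not depend on $W$, $\rho$, $E$ or $q$, and the rate does not depend on $q$.

On the line, the theorem covers the whole spectrum $\Sigma=\supp\rho+[-2,2]$ except for finitely many points, and it gives the rate predicted in \eqref{gogolin}.

\begin{corollary}\label{Cor-line}
Assume that $W=1$. Then the conclusion of Theorem \ref{Thm-main} holds for every $E\in\supp\rho+(-2,2)$. Moreover, if $\bb EV(b)=0$ and $V$ is replaced by $\ee V$, then, for $0<|E|<2$, as $\ee\downarrow0$,
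\begin{align*}
\kappa(E)=\frac{\ee^2\,\bb EV(b)^2}{4(4-E^2)}+O(\ee^3).
\end{align*}
\end{corollary}

The classical expansion $\gamma(E)=\ee^2\bb EV(b)^2/(2(4-E^2))+O(\ee^3)$, see \cite{PF92}, then shows that $\kappa(E)/\gamma(E)\to1/2$.

The next statement gives the exact rate of dynamical localization in expectation. Denote by $\one_n$ the projection of $\ell^2(\bb S)$ onto the $n$-th column.

\begin{corollary}\label{Cor-dynamics}
Let $W\geq1$ and let $I$ be an open interval that meets $\Sigma$. Then, for every $q\in[1,2]$,
\begin{align*}
\lim_{n\to\infty}-\frac1n\log\bb E\sup_{t\in\bb R}\big\|\one_0\,e^{-\ii tH}\one_I(H)\,\one_n\big\|^q=\inf_{E\in I\cap\Sigma}\kappa(E).
\end{align*}
\end{corollary}

We do not prove that the convergence in Theorem \ref{Thm-main} is uniform in $E$, and we do not compute the weak disorder limit of the constant. Singular laws, such as Bernoulli potentials, are not covered.

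\subsection{Heuristics for the exponent $3/2$}
This subsection is not used in the proofs. Read from $a$ towards $b$, the logarithm of $\phi_b$ behaves like a random walk $S_k$ with drift $\gamma$. Hence $p_{n,2}$ resembles
\begin{align*}
\bb E\Big(\sum_{k=0}^ne^{2S_k}\Big)^{-1}.
\end{align*}
Conservation of the symplectic form makes the growth rate of $\bb Ee^{sS_n}$ symmetric under $s\mapsto-2-s$. Weighting the paths by $e^{-S_n}$ therefore removes the drift, at the cost of a factor $e^{-\kappa n}$. What remains is the mean of $e^{S_n}/\sum_ke^{2S_k}$ for a centered walk. It comes from the paths that stay below a bounded level and end near that level, and these have probability of order $n^{-3/2}$. Thus the average is carried by rare eigenfunctions with one peak near $a$ and another near $b$. On the line, this picture is close to the one proposed in \cite{ISOF12}.

\subsection{Proof strategy and organization of the paper}
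When $W\geq2$, the description above hides a difficulty. The solutions that decay at $-\infty$ form a space of dimension $W$, and $\phi_b$ follows the direction of slowest growth in this space. This direction is selected by the matrices that are still to come, so that $\log\|\phi_b(k)\|$ is not an adapted process.

We use the method that Grama, Quint and Xiao \cite{GQX1} introduced to construct the target harmonic measure of a conditioned walk on a linear group. Their method has two steps. The duality between vectors and linear forms writes a reversed walk as a dual Markov walk plus a perturbation depending on the future. The perturbation is then replaced by functions of finitely many coordinates. We apply both steps to the bundle of decaying solutions and its dual. The theorems of \cite{GQX1,GQX2} cannot be quoted, since the matrices are no longer independent after the change of measure, so we prove what we need.

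In Section \ref{sec-dual} we define the dual walk and the change of measure. We show that the new walk is centered when the density of states is positive. In Section \ref{sec-reversal} we establish the reversal identity and the approximation property of the perturbation. We then derive our results from an abstract statement, Theorem \ref{Thm-abstract}, which is formulated in Section \ref{sec-abstract}. Section \ref{sec-killed} treats the killed walk without perturbation, and Section \ref{sec-finite} proves Theorem \ref{Thm-abstract}. Sections \ref{sec-abstract}--\ref{sec-finite} do not rely on the earlier ones.

\subsection{Motivation and related work}
Formula \eqref{gogolin} belongs to the standard physical theory of one-dimensional localization \cite{LGP88}. We know of no earlier proof of it at fixed disorder, even for $W=1$.

Exponential upper bounds for mean eigenfunction correlators go back to Kunz and Souillard \cite{KS80}; see also \cite{AW15}. For $W=1$, our operator $P$ is a form of one of their integral operators. Almost sure decay on strips is governed by the Lyapunov exponents, see Macera and Sodin \cite{MS22} and Goldsheid and Sodin \cite{GS22}. The shape of a typical eigenfunction on the line is described in \cite{RV18,Duc19}. Jitomirskaya, Kr\"uger and Liu \cite{JKL20} computed the exact rate of dynamical localization in expectation for the almost Mathieu operator, where it equals the Lyapunov exponent. Corollary \ref{Cor-dynamics} solves the same problem for the Anderson model, where $\kappa$ takes the place of $\gamma$.

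For compactly supported functions of the product $g_n\cdots g_1$, the factor $n^{-3/2}$ on $\mathrm{SL}(2,\bb R)$ appears in Bougerol's local limit theorem \cite{Bou81}. That theorem does not apply to \eqref{def-p}, because the normalization of an eigenfunction involves the whole path. Moreover, for $W\geq2$ only one singular value is constrained in our problem. The symmetry $s\mapsto-2-s$ is the functional equation of spherical functions, and it is familiar for generalized Lyapunov exponents \cite{Van10}.

For walks with independent increments, means of inverse exponential sums were analysed in \cite{LP97,GKV03}. We borrow from this literature the reduction to the two ends of the path. Conditioned local limit theorems with dependent increments are proved in \cite{GLL20} for finite Markov chains and in \cite{GQX2} for the norm cocycle. Our proof in Section \ref{sec-killed} is different. It uses a square root singularity of a resolvent, as in the factorization method \cite{Pre69} and in threshold expansions for Schr\"odinger operators \cite{JK79}.

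\section{The dual walk and its change of measure}\label{sec-dual}

In Sections \ref{sec-dual} and \ref{sec-reversal} the energy is fixed unless stated otherwise.

\subsection{Transition densities}
Let $\bb X$ be the compact manifold of pairs $x=(F,L)$, where $L\subset\bb R^{2W}$ is a Lagrangian subspace and $F$ is a hyperplane of $L$. The group $\bb K=\bb G\cap\mathrm O(2W)$, which is isomorphic to $\mathrm U(W)$, acts transitively on $\bb X$. Let $dx$ be the $\bb K$-invariant probability measure. Define the cocycle
\begin{align*}
\sigma(g,x)=\log|\det g_{|L}|-\log|\det g_{|F}|,
\end{align*}
with determinants computed in orthonormal bases. Thus $e^{\sigma(g,x)}$ is the norm of the map $L/F\to gL/gF$ induced by $g$. The dual walk started at $x$ is
\begin{align*}
X_n=(F_n,L_n)=g_n\cdots g_1x,\qquad S_n=\sigma(g_n\cdots g_1,x).
\end{align*}
Fix an integer $c_0$ that bounds $|\sigma(g,x)|$ and $\log\|g\|$ for $g\in\supp\mu$ and $x\in\bb X$. A subset of $\bb X$ is called invariant if every $g\in\supp\mu$ maps it into itself.

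We use the following known facts. For every $E$, the semigroup generated by $\supp\mu$ is Zariski dense in $\bb G$ \cite{GM89,Gol95}. As a consequence \cite{GR85,GM89,BQ16}, we have $\gamma>0$, and there is a probability measure $\nu$ on $\bb X$ such that, for every starting point, the law of $X_n$ converges weakly to $\nu$ and $S_n/n\to\gamma$ almost surely. In particular, the set $\bb X_0=\supp\nu$ is invariant, and
\begin{align}\label{minimal}
\text{every non-empty closed invariant set contains }\bb X_0 .
\end{align}

The next lemma is a smoothing statement in the spirit of \cite{RS88}.

\begin{lemma}\label{Lem-smooth}
For some $m\geq1$, the law of $g_m\cdots g_1$ has a continuous compactly supported density with respect to the Haar measure of $\bb G$.
\end{lemma}

\begin{proof}
Let $\mathcal Y$ be the set of matrices \eqref{transfer} with an arbitrary complex diagonal matrix $V_k$. Let $\mathcal Z_k$ be the Zariski closure of $\mathcal Y^k$ in $\mathrm{Sp}(2W,\bb C)$. These varieties are irreducible and their dimensions are non-decreasing, so $\dim\mathcal Z_k=\dim\mathcal Z_{k+1}$ for some $k$. Then $g\mathcal Z_k=\mathcal Z_{k+1}=\mathcal Z_kg$ for all $g\in\mathcal Y$. By Zariski density, $\mathcal Z_k$ is invariant under all conjugations. Its stabilizer for left translations is therefore a closed normal subgroup. It contains the infinite set $\mathcal Y^{-1}\mathcal Y$, so it is the whole group.

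Hence the polynomial map $(V_1,\ldots,V_k)\mapsto g_k\cdots g_1$ is dominant. We can thus select $\dim\bb G$ of the variables so that the corresponding Jacobian $J$, relative to the Haar measure, is a non-zero polynomial. There is $\beta>0$ with $\bb P(|J|\leq\eta)\leq c\eta^\beta$ for all $\eta>0$. When the other variables are frozen, B\'ezout's theorem bounds the number of preimages of a point at which $J\neq0$. The area formula and the boundedness of $\rho$ give, for a Borel set $B\subset\bb G$ of Haar measure $|B|$,
\begin{align*}
\mu^{*k}(B)\leq c\inf_{\eta>0}\big(\eta^\beta+|B|/\eta\big)\leq c|B|^{\beta/(1+\beta)} .
\end{align*}
So $\mu^{*k}$ has a compactly supported density, and applying the bound to its level sets shows that this density is in $L^{1+\beta/2}$. By Young's inequality, some convolution power has a density in $L^2$. The convolution square of that power has a continuous density.
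\end{proof}

The group $\bb G$ acts transitively on $\bb X\times\bb R$ by $g(x,u)=(gx,u+\sigma(g,x))$. Hence $(g,x)\mapsto(x,gx,\sigma(g,x))$ is a submersion. Integrating the density of Lemma \ref{Lem-smooth} along its fibres, we obtain that
\begin{align}\label{joint-density}
(X_m,S_m)\text{ has a density at }(x',u)\text{ that is continuous in }(x,x',u).
\end{align}
Let $f_n(x,x')$ be the density of $X_n$, for $n\geq m$. We have
\begin{align*}
f_{n+2m}(x,x')=\int_{\bb X}f_m(x,y)\,\bb Ef_m(g_n\cdots g_1y,x')\,dy .
\end{align*}
The functions $f_m(\cdot,x')$ form a compact subset of $C(\bb X)$. By dominated convergence,
\begin{align}\label{density-conv}
f_n(x,x')\to f_\infty(x')\quad\text{uniformly in }(x,x'),
\end{align}
where $f_\infty$ is a continuous density of $\nu$. The set $\bb X_0$ is the closure of the open set $\{f_\infty>0\}$.

\subsection{Square-summable solutions}\label{sec-weyl}
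Since $\gamma>0$, Oseledets' theorem shows that, almost surely, the Cauchy data $\Psi_k$ of the solutions that are square-summable at $-\infty$ form a space $L_k^-$ of dimension $W$. It is Lagrangian, because the Wronskian of two such solutions is constant and tends to zero. It is a function of $(V_l)_{l\leq k}$, and $L_k^-=g_kL_{k-1}^-$. Its law is therefore stationary. By \eqref{density-conv}, this law is the projection of $\nu$, and it is absolutely continuous. By reflection, the analogous space $L_k^+$ at $+\infty$ is a function of $(V_l)_{l>k}$ with an absolutely continuous law.

Let $b=(n+1,i)$. Almost surely $L_n^-$ and $L_{n+1}^+$ are graphs over the column $n+1$. A square-summable solution outside $b$ then satisfies $\phi(n)=M^-\phi(n+1)$ and $\phi(n+2)=M^+\phi(n+1)$, where $M^\pm$ are independent symmetric matrices with absolutely continuous laws. The remaining equations are
\begin{align*}
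(M^-+M^++A+V_{n+1}-E)\phi(n+1)\in\bb R\,\delta_i,\qquad\phi(b)=1 .
\end{align*}
The principal minor obtained by deleting the index $i$ does not involve $V(b)$ and is almost surely non-zero. This proves that $\phi_b$ exists and is unique. It also shows that
\begin{align}\label{right-data}
v_b\text{ and }(\phi_b(k))_{k\geq n}\text{ are functions of }L_n^-\text{ and }\omega^+=(V_{n+k})_{k\geq1}.
\end{align}
Up to a shift of the index $k$, these functions do not depend on $n$.

To prove \eqref{averaging}, freeze the potential outside $b$, and let $\varsigma_v$ be the spectral measure of $\delta_b$ when $V(b)=v$. The spectral averaging formula \cite{SW86} states that $\int_{\bb R}\varsigma_v\,dv$ is the Lebesgue measure. By Fubini's theorem, for almost every frozen potential, $\phi_b$ exists and is unique for almost every $E$. So, for almost every $v$, the measure $\varsigma_v$ is carried by such energies. If $\psi(b)\neq0$ and $E_\psi$ is such an energy, then $\psi=\pm\phi_b/\|\phi_b\|$ and $v=v_b$ at $E=E_\psi$. The conditional expectation of the sum in \eqref{averaging} is therefore
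\begin{align*}
\iint\rho(v_b)\,\Theta\big(E,\phi_b/\|\phi_b\|\big)\,\varsigma_v(dE)\,dv
=\int\rho(v_b)\,\Theta\big(E,\phi_b/\|\phi_b\|\big)\,dE,
\end{align*}
and \eqref{averaging} follows.

\subsection{The change of measure}
Let $\bb Y$ be the set of all $(F,L)\in\bb X$ such that $L$ belongs to the projection of $\bb X_0$. It is compact and invariant, and it contains $\bb X_0$. Almost surely, $(F,L_0^-)\in\bb Y$ for every hyperplane $F$ of $L_0^-$. Consider the positive operator
\begin{align*}
P\varphi(x)=\bb E\big[e^{-\sigma(g_1,x)}\varphi(g_1x)\big].
\end{align*}
It acts on $C(\bb X)$ and on $C(\bb Y)$. By \eqref{joint-density}, $P^m$ is compact on both spaces.

\begin{lemma}\label{Lem-radius}
The limit \eqref{def-kappa} exists and is continuous in $E$. The spectral radius of $P$ is $e^{-\kappa}$, both on $C(\bb X)$ and on $C(\bb Y)$.
\end{lemma}

\begin{proof}
Let $U_d$ be the span of the first $d$ coordinate vectors. For subspaces of dimension $d$, let $|\langle U,U'\rangle|$ be the modulus of the scalar product of their unit $d$-vectors. Write $g=k'\mathrm{diag}(s_1,\ldots,s_W,s_1^{-1},\ldots,s_W^{-1})k$ with $k,k'\in\bb K$. If $\dim U=d\leq W$, then $|\det g_{|U}|/(s_1\cdots s_d)$ lies between $|\langle kU,U_d\rangle|$ and $1$. Hence
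\begin{align}\label{cartan}
\frac{|\langle kF,U_{W-1}\rangle|}{s_W(g)}\leq e^{-\sigma(g,x)}\leq\frac1{s_W(g)\,|\langle kL,U_W\rangle|}.
\end{align}
Set $r_n=\bb E[s_W(g_n\cdots g_1)^{-1}]$. The integral of $|\langle kF,U_{W-1}\rangle|$ over $\bb X_0$ is positive and continuous in $k$. So the first inequality gives $\sup_{\bb Y}P^n1\geq cr_n$.

For the converse, write $L$ as the graph of a symmetric matrix $M$ over $U_W$. Then $|\langle L,U_W\rangle|=\det(I+M^2)^{-1/2}$, and the invariant measure is $c\det(I+M^2)^{-(W+1)/2}dM$. In terms of the eigenvalues $y_l$ of $M$, the Jacobian $\prod_{l<l'}|y_l-y_{l'}|$ is at most $\prod_l(1+y_l^2)^{(W-1)/2}$. It follows that $|\langle L,U_W\rangle|^{-(1-\eta)}$ is integrable for every $\eta\in(0,1)$. Now $|S_n|$ and $\log s_W(g_n\cdots g_1)$ are at most $c_0n$. Using \eqref{joint-density}, and then \eqref{cartan} raised to the power $1-\eta$, we get
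\begin{align*}
\sup_{\bb X}P^{n+m}1\leq c\int_{\bb X}P^n1\,dx\leq c_\eta e^{2\eta c_0n}r_n .
\end{align*}
As $\eta$ is arbitrary, the two spectral radii agree and are equal to $\lim r_n^{1/n}$.

A change of $E$ amounts to a translation of $\rho$, and translations are continuous in $L^1$. So $P$, acting on $C(\bb X)$, is norm continuous in $E$. Its non-zero spectrum consists of isolated eigenvalues of finite multiplicity, hence its spectral radius is continuous. This radius is at least $e^{-c_0}$, and the continuity of $\kappa$ follows.
\end{proof}

\begin{lemma}\label{Lem-eigen}
There is a strictly positive function $h\in C(\bb Y)$ with $Ph=e^{-\kappa}h$.
\end{lemma}

\begin{proof}
Since $P$ is positive and $P^m$ is compact, $r=e^{-\kappa}$ is a pole of the resolvent on $C(\bb Y)$, of some order $d\geq1$. Set $h=\lim_{z\downarrow r}(z-r)^d(z-P)^{-1}1$. Then $h\geq0$ and $Ph=rh$. Also $h\neq0$, because $\|(z-P)^{-1}\|=\|(z-P)^{-1}1\|$ for $z>r$.

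For a non-zero linear form $\xi$ on $L$, we have
\begin{align}\label{dual-norm}
\|\xi\|\,P^n1(\ker\xi,L)=\bb E\big\|\xi\circ(g_n\cdots g_1)^{-1}\big\|.
\end{align}
Expanding the resolvent in powers of $P$, we see that $\xi\mapsto\|\xi\|h(\ker\xi,L)$ is a seminorm on $L^*$.

Suppose that $h$ vanishes somewhere. Its zero set is closed and invariant, so it contains $\{f_\infty>0\}$ by \eqref{minimal}. If $L$ is in the projection of this open set, then the seminorm vanishes on an open subset of $L^*$, hence identically. Such subspaces $L$ are dense in the projection of $\bb X_0$. Thus $h=0$ on $\bb Y$, a contradiction.
\end{proof}

For $x\in\bb Y$, define a law $\bb Q_x$ for the sequence $(g_k)_{k\geq1}$ by requiring that, on the first $n$ coordinates,
\begin{align}\label{def-Q}
d\bb Q_x=e^{\kappa n-S_n}\frac{h(X_n)}{h(x)}\,d\bb P .
\end{align}
We also write $\bb Q_x(\cdot)$ for the expectation. Under these laws, $(X_n,S_n)$ is a Markov walk in the sense of Subsection \ref{sec-setting}. It satisfies condition \textbf{H1} of that subsection by \eqref{joint-density}, and condition \textbf{H2} by \eqref{density-conv}. We denote by $\lambda(t)$ the leading eigenvalue introduced there.

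\subsection{Centering}
We now use the assumption on the density of states. Let $F$ be an isotropic subspace of dimension $W-1$, and let $F^\perp$ be its symplectic orthogonal. The Lagrangian subspaces that contain $F$ correspond to the lines of the Euclidean plane $F^\perp/F$. We call the set of these pairs $(F,L)$ the \emph{circle over $F$}. The measure $dx$ induces the uniform probability on each circle.

The symplectic form induces the area form on $F^\perp/F$. Hence every $g\in\bb G$ induces an area-preserving map $g_F:F^\perp/F\to(gF)^\perp/gF$. If the unit vector $v$ spans $L/F$, then $\|g_Fv\|=e^{\sigma(g,(F,L))}$. The map induced on the circle has derivative $\|g_Fv\|^{-2}$ at that point.

\begin{lemma}\label{Lem-circles}
If $\mathcal N_i(E)>0$ for some $i$, then $\bb X_0$ is a union of circles.
\end{lemma}

\begin{proof}
Take $b=(1,i)$ and let $\Phi_k$ be the Cauchy data of $\phi_b$, so that $0\neq\Phi_0\in L_0^-$. Given the potential, choose $F\subset L_0^-$ according to the conditional law of $\nu$ given $L=L_0^-$. Almost surely, $f_\infty(F,L_0^-)>0$ and, by absolute continuity, $\Phi_0\notin F$. With positive probability we also have $v_b\in\supp\rho$.

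Fix such an outcome and replace $V(b)$ by $v_b$. We obtain matrices $g_k\in\supp\mu$ with $g_k\cdots g_1\Phi_0=\Phi_k\to0$. Let $v\neq0$ be the class of $\Phi_0$ in $F^\perp/F$ and put $G_k=(g_k\cdots g_1)_F$. Then $G_kv\to0$.

The set $\bb X_0$ contains an open arc $O$ around $\bb Rv$ in the circle over $F$. For unit vectors $v'$ with direction outside $O$, we have
\begin{align*}
\|G_kv'\|\geq\frac{|v\wedge v'|}{\|G_kv\|}\to\infty
\end{align*}
uniformly. Hence the measure of the complement of $G_kO$ tends to zero. Since $\bb X_0$ is closed and invariant, it contains the whole circle over any limit point of the sequence $g_k\cdots g_1F$. The union of the circles contained in $\bb X_0$ is thus non-empty. It is closed and invariant, so it equals $\bb X_0$ by \eqref{minimal}.
\end{proof}

\begin{lemma}\label{Lem-even}
If $\mathcal N_i(E)>0$ for some $i$, then the function $\lambda$ is even.
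\end{lemma}

\begin{proof}
Let $G$ be an area-preserving linear map between Euclidean planes. A change of variables on the circle gives $\int\|Gv\|^sdv=\int\|G^{-1}v\|^{-2-s}dv$. As $G$ and $G^{-1}$ have the same singular values, this equals $\int\|Gv\|^{-2-s}dv$. By Lemma \ref{Lem-circles}, the convex function
\begin{align*}
\Lambda(s)=\limsup_{n\to\infty}\frac1n\log\int_{\bb X_0}\bb Ee^{s\sigma(g_n\cdots g_1,x)}dx
\end{align*}
therefore satisfies $\Lambda(s)=\Lambda(-2-s)$. For small real $u$, the operator $\varphi\mapsto\bb Q_x(e^{uS_1}\varphi(X_1))$ has a real eigenfunction close to $1$, with eigenvalue $\lambda(-\ii u)$. By \eqref{def-Q},
\begin{align}\label{Lambda}
\Lambda(-1+u)=-\kappa+\log\lambda(-\ii u).
\end{align}
So $\lambda(-\ii u)=\lambda(\ii u)$, and we conclude by analyticity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop-rate}]
In view of Lemma \ref{Lem-radius}, only the inequalities remain. By \eqref{Lambda} and \eqref{variance} below, $\Lambda(-1+u)=-\kappa+\upsilon^2u^2/2+O(u^4)$ with $\upsilon>0$. So $-1$ is the strict minimum of $\Lambda$, and $-\kappa<\Lambda(0)=0$. Jensen's inequality gives $\Lambda(-1+u)\geq(-1+u)\gamma$. Taking $u>0$ small, we get $\kappa<\gamma$.
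\end{proof}

\section{The reversed walk and the proof of the main results}\label{sec-reversal}

\subsection{The reversal identity}
Let $X_0=(F_0,L_0)\in\bb Y$ and let $\xi_0$ be a unit linear form on $L_0$ with kernel $F_0$. Then
\begin{align*}
\xi_k=e^{S_k}\,\xi_0\circ(g_k\cdots g_1)^{-1}
\end{align*}
is a unit form on $L_k$ with kernel $F_k$. For $k\leq l$, define
\begin{align*}
C_{k,l}=e^{S_l-S_k}(g_l\cdots g_{k+1})^{-1}:L_l\to L_k .
\end{align*}
We have $\xi_k\circ C_{k,l}=\xi_l$ and $C_{k,l}C_{l,n}=C_{k,n}$.

Take $\Phi_n\in L_n\setminus F_n$ and transport it backwards, by setting $\Phi_k=(g_n\cdots g_{k+1})^{-1}\Phi_n$ for $0\leq k\leq n$. With $u_k=\Phi_k/\xi_k(\Phi_k)$, we obtain
\begin{align}\label{reversal}
\frac{\Phi_k}{\xi_0(\Phi_0)}=e^{S_k}u_k,\qquad u_k=C_{k,n}u_n,\qquad\|u_k\|\geq1 .
\end{align}
In other words,
\begin{align*}
\log\|\Phi_k\|-\log\|\Phi_0\|=S_k+\log\|u_k\|-\log\|u_0\| .
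\end{align*}
This is the cohomological identity behind the reversal lemma of \cite{GQX1}, written for the pair $(L_k,L_k^*)$. The perturbation $\log\|u_k\|$ depends on $g_{k+1},\ldots,g_n$ and on $\Phi_n$. It vanishes when $W=1$.

\subsection{Approximation of the perturbation}
Let $w_k\in L_k$ be the unit vector orthogonal to $F_k$ with $\xi_k(w_k)=1$. For $k\leq p$, we approximate $u_k$ by $C_{k,p}w_p$, which depends only on the first $p$ steps. For $k<l$, let $Y_{k,l}$ be the norm of the restriction of $C_{k,l}$ to $F_l$, and set $Y_{k,k}=1$.

\begin{lemma}\label{Lem-telescope}
For $0\leq k\leq p\leq n$, we have
\begin{align*}
\|u_k-C_{k,p}w_p\|\leq c\|u_n\|\sum_{l=p}^nY_{k,l},\qquad
\|u_k\|\leq c\|u_n\|\sum_{l=k}^nY_{k,l}.
\end{align*}
\end{lemma}

\begin{proof}
We write
\begin{align*}
u_k-C_{k,p}w_p=\sum_{l=p}^{n-1}C_{k,l}(C_{l,l+1}w_{l+1}-w_l)+C_{k,n}(u_n-w_n).
\end{align*}
The vector $C_{l,l+1}w_{l+1}-w_l$ is bounded and lies in $F_l$. The vector $u_n-w_n$ is the orthogonal projection of $u_n$ onto $F_n$. Since $\|u_n\|\geq1$, the first bound follows. The second follows from the case $p=k$.
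\end{proof}

\begin{lemma}\label{Lem-contraction}
There exist $c,\beta>0$ such that $\bb Q_x(Y_{0,n}^{1/2})\leq ce^{-\beta n}$ for all $x\in\bb Y$ and $n\geq0$.
\end{lemma}

\begin{proof}
For $W=1$ there is nothing to prove, so let $W\geq2$. The norm of $(g_n\cdots g_1)^{-1}:L_n\to L_0$ is at most the sum of the norms $\|\xi\circ(g_n\cdots g_1)^{-1}\|$ over an orthonormal basis of $L_0^*$. By \eqref{dual-norm}, \eqref{def-Q} and Lemma \ref{Lem-eigen},
\begin{align}\label{first-moment}
\bb Q_x(Y_{0,n})\leq ce^{\kappa n}\sup_{\bb Y}P^n1\leq c .
\end{align}

Let $\bb Y'$ be the compact set of triples $(F',F,L)$, where $(F,L)\in\bb Y$ and $F'$ is a hyperplane of $F$. Let $X_n'$ be the image of such a triple under $g_n\cdots g_1$, and let $e^{S_n'}$ be the norm of the map induced on $F/F'$. If $\eta$ is a unit form on $F$ with kernel $F'$, then the form $\eta\circ C_{0,n}$ on $F_n$ has norm $e^{S_n-S_n'}$.

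For $z\in\bb C$, consider the operator $T_z\varphi=\bb Q_x(e^{z(S_1-S_1')}\varphi(X_1'))$ on $C(\bb Y')$. It is an entire function of $z$. The argument that gave \eqref{joint-density} shows that $(X_m',S_m,S_m')$ has a jointly continuous density. So $T_z^m$ is compact, and the walk $(X_n',S_n-S_n')$ satisfies \textbf{H1}. By Lemma \ref{Lem-Fourier}, $\|T_\ii^m\|<1$. The analytic Fredholm theorem then shows that $I-T_z^m$ is invertible outside a discrete set of values of $z$.

For real $z$, let $\ell(z)$ be the logarithm of the spectral radius of $T_z$. It is convex by H\"older's inequality. We have $\ell(0)=0$, and $\ell(1)\leq0$ by \eqref{first-moment}. If $\ell(1/2)=0$, then $\ell$ vanishes on $[0,1]$. By the Krein--Rutman theorem, $1$ is then an eigenvalue of $T_z^m$ for every $z\in[0,1]$, which is impossible. Hence $\ell(1/2)<0$. Summing over an orthonormal basis of forms $\eta$ completes the proof.
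\end{proof}

\subsection{Proof of Theorem \ref{Thm-main} and of its corollaries}
Let $a=(0,j)$ and $b=(n+1,i)$. Set $\omega^-=(V_k)_{k\leq0}$ and $\omega^+=(V_{n+k})_{k\geq1}$. These sequences are independent of each other and of $g_1,\ldots,g_n$, and their laws do not depend on $n$.

The form $\Psi_0\mapsto\psi(a)$ is almost surely non-zero on $L_0^-$. We write it as $\alpha\xi_0$, with $\|\xi_0\|=1$ and $0<\alpha\leq1$. We start the dual walk at $X_0=(\ker\xi_0,L_0^-)\in\bb Y$, which is a function of $\omega^-$. Then $L_k=L_k^-$ for all $k\geq0$.

\begin{proof}[Proof of Theorem \ref{Thm-main}]
Let $\Phi_k$ be the Cauchy data of $\phi_b$, and let $n\geq m$. By \eqref{right-data}, the non-zero vector $\Phi_n\in L_n$ is a function of $(L_n,\omega^+)$. As $X_n$ has a density and is independent of $\omega^+$, we have $\Phi_n\notin F_n$ almost surely. So \eqref{reversal} applies.

Let $J^-$ be the linear map that sends $\Psi_0\in L_0^-$ to the square-summable sequence $(\Psi_k)_{k<0}$. It is a function of $\omega^-$. Set
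\begin{align*}
J^+=\frac{\big(\sum_{k>n}\|\Phi_k\|^2\big)^{1/2}}{|\xi_n(\Phi_n)|},\qquad
\theta^-=(\sqrt2\alpha)^qh(X_0),\qquad\theta^+=\frac{\rho(v_b)}{h(X_n)} .
\end{align*}
The quantities $\theta^+$, $J^+$ and, up to its sign, $u_n$ are fixed functions of $(X_n,\omega^+)$. Where they are undefined, we set them equal to $0$, $0$ and $w_n$ respectively. Define
\begin{align}\label{def-Z}
Z_n^2=\|J^-u_0\|^2+\sum_{k=0}^ne^{2S_k}\|u_k\|^2+e^{2S_n}(J^+)^2 .
\end{align}
Since $\sum_k\|\Phi_k\|^2=2\|\phi_b\|^2$, identity \eqref{reversal} gives $|\phi_b(a)|/\|\phi_b\|=\sqrt2\alpha/Z_n$. By \eqref{def-p} and \eqref{def-Q},
\begin{align}\label{representation}
p_{n+1,q}^{i,j}(E)=e^{-\kappa n}\,\bb Q\big(\theta^-\theta^+e^{S_n}Z_n^{-q}\big).
\end{align}
Here, under $\bb Q$, the sequences $\omega^\pm$ keep their joint law, and the walk has conditional law $\bb Q_{X_0}$.

We check the assumptions of Theorem \ref{Thm-abstract}. Conditions \textbf{H1} and \textbf{H2} were noted after \eqref{def-Q}, and \textbf{H3} is Lemma \ref{Lem-even}. The functions $\theta^\pm$ are bounded. Since $\|u_k\|\geq1$, we have $Z_n\geq e^{S_k}$ for $0\leq k\leq n$. Condition \textbf{A1} follows from Lemma \ref{Lem-contraction} and the Markov property.

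To verify \textbf{A2}, let $1\leq p<n/2$ and set
\begin{align*}
(Z_p^-)^2&=\|J^-C_{0,p}w_p\|^2+\sum_{k=0}^pe^{2S_k}\|C_{k,p}w_p\|^2,\\
(Z_p^+)^2&=\sum_{k=n-p}^ne^{2(S_k-S_{n-p})}\|C_{k,n}u_n\|^2+e^{2(S_n-S_{n-p})}(J^+)^2 .
\end{align*}
Then $Z_p^-\geq1$ depends only on $\omega^-$ and $g_1,\ldots,g_p$. The variable $Z_p^+$ is a function of $(X_{n-p},g_{n-p+1},\ldots,g_n,\omega^+)$, and this function does not depend on $n$. With $Z_{n,p}$ as in \eqref{def-Znp}, the triangle inequality in $\ell^2$ gives
\begin{align*}
|Z_n-Z_{n,p}|\leq(1+\|J^-\|)\sum_{k=0}^pe^{S_k}\|u_k-C_{k,p}w_p\|+\sum_{p<k<n-p}e^{S_k}\|u_k\| .
\end{align*}
By Lemma \ref{Lem-telescope}, the bound \eqref{A2} holds with $D^-=c(1+\|J^-\|)$ and $D^+=\|u_n\|+J^+$. For $p=0$ it follows in the same way from \eqref{def-Z}.

Finally, $\theta^->0$ almost surely. Let $\bar\rho(x)$ be the mean of $\rho(v_b)$ over $\omega^+$ when $X_n=x$. This function depends only on $L$, and $\int\bar\rho\,d\nu=\mathcal N_i(E)>0$. By \eqref{density-conv}, there is $k$ with $\inf_x\bb E\bar\rho(g_k\cdots g_1x)>0$. The density in \eqref{def-Q} is bounded below at time $k$, so \eqref{nondegenerate} holds. The result now follows from \eqref{representation} and Theorem \ref{Thm-abstract}.
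\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor-line}]
Here $\bb X$ is the projective line. Let $E\in\supp\rho+(-2,2)$. Uncountably many $v\in\supp\rho$ satisfy $|E-v|<2$, so $\supp\mu$ contains a conjugate of an irrational rotation. By stationarity and continuity, the non-empty open set $\{f_\infty>0\}$ is invariant. Hence it is the whole circle. Thus $M^\pm$, and with them $v_b=E-M^--M^+$, have positive densities on $\bb R$. This gives $\mathcal N_1(E)>0$.

For the expansion, write $E=2\cos k$ and introduce Pr\"ufer coordinates $(R\sin\vartheta,R\sin(\vartheta-k))$ on $\bb R^2$. Using the norm $R$ does not change the spectral radius of $P$. Put $\zeta=-\ee V(b)/\sin k$. One transfer matrix multiplies $R^2$ by $1+\zeta\sin2\vartheta+\zeta^2\sin^2\vartheta$ and sends $\vartheta$ to $\vartheta+k+O(\ee)$. Hence
\begin{align*}
P1(\vartheta)=1+\bb E(\zeta^2)\,y(\vartheta)+O(\ee^3),\qquad
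y(\vartheta)=-\tfrac12\sin^2\vartheta+\tfrac38\sin^22\vartheta .
\end{align*}
The mean of $y$ is $-1/16$. As $e^{2\ii k}\neq1$ and $e^{4\ii k}\neq1$, there is a $\pi$-periodic trigonometric polynomial $\varphi$ with $y(\vartheta)+\varphi(\vartheta+k)-\varphi(\vartheta)=-1/16$. The function $h_\ee=1+\bb E(\zeta^2)\varphi$ is positive for small $\ee$, and uniformly in $\vartheta$,
\begin{align*}
Ph_\ee=\big(1-\bb E(\zeta^2)/16+O(\ee^3)\big)h_\ee .
\end{align*}
As $P$ is positive, $e^{-\kappa}=1-\bb E(\zeta^2)/16+O(\ee^3)$. It remains to use $4\sin^2k=4-E^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor-dynamics}]
Let $\kappa_I=\inf_{I\cap\Sigma}\kappa$. The norms in the statement are at most $1$. So it is enough to bound the expectation from below for $q=2$ and from above for $q=1$. Fix $\eta>0$.

For $q=2$, by \eqref{wiener}, the expectation is at least $W^{-1}\sum_i\int_Ip_{n,2}^{i,1}(E)dE$. The support of the measure $\sum_i\mathcal N_i(E)dE$ is $\Sigma$, and $\kappa$ is continuous. So the set of $E\in I$ with $\kappa(E)<\kappa_I+\eta$ and $\sum_i\mathcal N_i(E)>0$ has positive measure. By Theorem \ref{Thm-main} and Fatou's lemma, the expectation exceeds $e^{-(\kappa_I+\eta)n}$ for large $n$.

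For $q=1$, we bound each matrix element by $\sum_{E_\psi\in I}|\psi(a)\psi(b)|$, where $a=(0,j)$ and $b=(n+1,i)$. An eigenfunction satisfies $|\psi(b)|\leq\|\Psi_{n+1}\|$ and $\|\Psi_n\|\leq c\|\Psi_{n+1}\|$. Hence
\begin{align*}
|\psi(a)\psi(b)|\leq c\sum_{b'}\psi(b')^2\,\frac{|\psi(a)|}{\|\Psi_n\|},
\end{align*}
where $b'$ runs over the columns $n+1$ and $n+2$. The Cauchy data of $\phi_{b'}$ satisfy $\Phi_n\in L_n^-$, so
\begin{align*}
|\phi_{b'}(a)|=\alpha e^{-S_n}|\xi_n(\Phi_n)|\leq e^{-S_n}\|\Phi_n\| .
\end{align*}
Applying \eqref{averaging} at each site $b'$, we get
\begin{align*}
\bb E\sum_{E_\psi\in I}|\psi(a)\psi(b)|\leq c\int_{I\cap\Sigma}\|P^n\|_{C(\bb X)}\,dE .
\end{align*}
The norms $\|P^n\|$ are submultiplicative in $n$ and continuous in $E$. By Lemma \ref{Lem-radius} and compactness, $\|P^n\|\leq c_\eta e^{-(\kappa_I-\eta)n}$ uniformly on the closure of $I\cap\Sigma$. Letting $\eta\to0$ concludes the proof.
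\end{proof}

\section{Markov walks with perturbations depending on the future}\label{sec-abstract}

\subsection{Setting and assumptions}\label{sec-setting}
From now on, $\bb Y$ is any compact metric space with a Borel measure $dx$ of total mass at most $1$. A \emph{Markov walk} is a family $(\bb Q_x)_{x\in\bb Y}$ of laws for a sequence of steps $(g_k,X_k,S_k-S_{k-1})_{k\geq1}$, with $X_0=x$ and $S_0=0$, such that, given the first $k$ steps, the later ones have law $\bb Q_{X_k}$. Here $X_k\in\bb Y$, $S_k\in\bb R$, and $g_k$ is a mark with values in a Polish space. We set $M_n=\max_{0\leq k\leq n}S_k$, and we write $\bb Q_x(Z;B)$ for $\bb Q_x(Z\one_B)$.

\smallskip
\noindent\textbf{H1.} There are integers $c_0,m\geq1$ such that $|S_1|\leq c_0$ and, under $\bb Q_x$, the pair $(X_m,S_m)$ has a density $d_m(x,x',u)$ that is continuous on $\bb Y\times\bb Y\times\bb R$.

\smallskip
\noindent\textbf{H2.} For some $k\geq1$, the measures $\bb Q_x(X_k\in\cdot)$, $x\in\bb Y$, all dominate the same non-zero measure.

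\smallskip
Under \textbf{H1}, the density $d_n$ of $(X_n,S_n)$ is bounded for $n\geq m$ and continuous for $n\geq2m$. For $t\in\bb C$, let $\widehat Q_t$ act on bounded Borel functions on $\bb Y$ by
\begin{align*}
\widehat Q_t\varphi(x)=\bb Q_x\big(e^{\ii tS_1}\varphi(X_1)\big).
\end{align*}
By Doeblin's theorem, $\widehat Q_0^n$ converges exponentially fast in norm to the integral against a stationary probability measure. By analytic perturbation theory, for small complex $t$ the operator $\widehat Q_t$ has a simple eigenvalue $\lambda(t)$ with $\lambda(0)=1$. This eigenvalue and its projection $\Pi_t$ are holomorphic in $t$, and the rest of the spectrum stays in a fixed disc of radius less than $1$. Our last assumption is a strong form of centering.

\smallskip
\noindent\textbf{H3.} The function $\lambda$ is even.

\begin{lemma}\label{Lem-Fourier}
Assume \textbf{H1}. Then $\|\widehat Q_t^m\|\leq1-c\min\{t^2,1\}$ for all $t\in\bb R$, and $\int_{\bb R}\|\widehat Q_t^{3m}\|dt<\infty$.
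\end{lemma}

\begin{proof}
The kernel of $\widehat Q_t^m$ is $\int e^{\ii tu}d_m(x,x',u)du$. With $\bb Q_x$-probability at least $1/2$, the point $x'=X_m$ satisfies $\int d_m(x,x',u)du\geq1/2$. The conditional density of $S_m$ is then bounded by $2\|d_m\|_\infty$ and supported in $[-mc_0,mc_0]$. For any phase $\vartheta$, the points $u$ of this interval such that $tu-\vartheta$ is within $\eta\min\{|t|,1\}$ of $2\pi\bb Z$ form a set of length at most $c\eta$. For a small fixed $\eta$, this set has conditional probability at most $1/2$. So the conditional characteristic function has modulus at most $1-c\min\{t^2,1\}$, which proves the first bound.

The operators $\widehat Q_t^m$ are uniformly bounded from $L^2(dx)$ to the bounded functions. Hence $\|\widehat Q_t^{3m}\|\leq c\|\widehat Q_t^m\|_{\mathrm{HS}}^2$, where the last norm is the Hilbert--Schmidt norm on $L^2(dx)$. This is integrable in $t$ by Plancherel's theorem.
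\end{proof}

Under \textbf{H1}--\textbf{H3}, $\lambda(t)$ is real for real $t$, since $\lambda(-t)=\overline{\lambda(t)}$. By Lemma \ref{Lem-Fourier},
\begin{align}\label{variance}
\lambda(t)=1-\upsilon^2t^2/2+O(t^4)\qquad\text{with }\upsilon>0 .
\end{align}

\subsection{The limit theorem}
Let $\omega^-$ and $\omega^+$ be independent random elements, and let $X_0\in\bb Y$ be a function of $\omega^-$. Under $\bb Q$, given $(\omega^-,\omega^+)$, the walk has law $\bb Q_{X_0}$. Under $\bb Q_x$, we also take $\omega^+$ independent of the walk. Let $\scr F_k$ be generated by $\omega^-$ and the first $k$ steps.

We consider random variables $Z_n$, which may depend on $\omega^\pm$ and on the whole path. The following conditions express that they can be approximated using finitely many steps at each end.

\smallskip
\noindent\textbf{A1.} For $0\leq k\leq l$, we are given $\scr F_l$-measurable variables $Y_{k,l}\geq0$ such that $\bb Q(Y_{k,l}^{1/2}\,|\,\scr F_k)\leq ce^{-\beta(l-k)}$, with $\beta>0$.

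\smallskip
\noindent\textbf{A2.} There are finite Borel functions $D^\pm\geq0$ and, for each $p\geq1$, an $\scr F_p$-measurable variable $Z_p^-\geq1$ and a Borel function $Z_p^+\geq0$, with the following property. Set $Z_{n,0}=0$ and
\begin{align}\label{def-Znp}
Z_{n,p}=\Big((Z_p^-)^2+e^{2S_{n-p}}Z_p^+(X_{n-p},g_{n-p+1},\ldots,g_n,\omega^+)^2\Big)^{1/2}.
\end{align}
Then, for $0\leq p<n/2$,
\begin{align}\label{A2}
|Z_n-Z_{n,p}|\leq D^-(\omega^-)\,D^+(X_n,\omega^+)\,\mathcal E_{n,p},\qquad
\mathcal E_{n,p}=\sum_{\substack{0\leq k\leq l\leq n\\ k\leq n-p,\ l\geq p}}e^{S_k}Y_{k,l}.
\end{align}

\begin{theorem}\label{Thm-abstract}
Assume \textbf{H1}--\textbf{H3}. Let $Z_n\geq e^{M_n}$ satisfy \textbf{A1} and \textbf{A2}, and let $\theta^\pm$ be bounded non-negative Borel functions. Then, for every $q>1$, the sequence
\begin{align*}
n^{3/2}\,\bb Q\Big(\theta^-(\omega^-)\,\theta^+(X_n,\omega^+)\,e^{S_n}Z_n^{-q}\Big)
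\end{align*}
has a finite limit. The limit is positive if $\theta^->0$ almost surely and, for some $k\geq1$,
\begin{align}\label{nondegenerate}
\inf_{x\in\bb Y}\bb Q_x\big(\theta^+(X_k,\omega^+)\big)>0 .
\end{align}
\end{theorem}

\section{The killed walk without perturbation}\label{sec-killed}

In this section we assume \textbf{H1}--\textbf{H3}. For $\ee\in\bb R$, let $\scr B_\ee$ be the space of Borel functions on $\bb Y\times\bb R$ with finite norm $\sup e^{\ee|s|}|\varphi(x,s)|$. Set
\begin{align*}
Q\varphi(x,s)&=\bb Q_x\big(\varphi(X_1,s+S_1)\big),\\
K_n\varphi(x,s)&=\bb Q_x\big(\varphi(X_n,s+S_n);\ s+M_n\leq0\big),\qquad n\geq0 .
\end{align*}
Let $\varphi_0$ be the indicator function of $\bb Y\times[-c_0,0]$.

\begin{proposition}\label{Prop-killed}
For every $\ee>0$, there is a bounded operator $K_\infty:\scr B_\ee\to\scr B_{-\ee}$ such that, in operator norm,
\begin{align*}
K_n=n^{-3/2}K_\infty+O(n^{-5/2}).
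\end{align*}
Moreover, there is $s_0>0$ such that $K_\infty\varphi_0(x,s)>0$ for all $x\in\bb Y$ and $s<-s_0$.
\end{proposition}

The operator $K_\infty$ plays the role of the product of the harmonic function and the target harmonic measure in \cite{GQX1,GQX2}. The proposition implies that, for $\ee>0$, $x\in\bb Y$, $s\leq0$ and $n\geq0$,
\begin{align}\label{ballot}
\bb Q_x\big(e^{\ee(s+S_n)};\ s+M_n\leq0\big)\leq c_\ee\,e^{\ee|s|}(n+1)^{-3/2}.
\end{align}
It suffices to prove the proposition for small $\ee$. For $|z|<1$ we write $\zeta=\sqrt{1-z}$, with $\operatorname{Re}\zeta>0$.

\subsection{The resolvent of the free walk}

\begin{lemma}\label{Lem-free}
View $R(z)=\sum_{n\geq0}z^nQ^n$, $|z|<1$, as an operator from $\scr B_\ee$ to $\scr B_{-\ee}$. It extends holomorphically to a neighbourhood of every point of the unit circle other than $1$. As a function of $\zeta$, it extends meromorphically to a neighbourhood of $0$, with a simple pole whose residue has rank one.
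\end{lemma}

\begin{proof}
For $n\geq3m$, Lemma \ref{Lem-Fourier} allows Fourier inversion of the operator with kernel $d_n(\cdot,\cdot,u)$. Summing over $n$, we obtain
\begin{align*}
R(z)\varphi(\cdot,s)&=\sum_{n<3m}z^nQ^n\varphi(\cdot,s)+\int_{\bb R}G_z(u)\varphi(\cdot,s+u)\,du,\\
G_z(u)&=\frac1{2\pi}\int_{\bb R}e^{-\ii tu}z^{3m}\widehat Q_t^{3m}(I-z\widehat Q_t)^{-1}dt .
\end{align*}
A kernel of norm at most $ce^{\ee|u|/2}$ defines in this way a bounded operator from $\scr B_\ee$ to $\scr B_{-\ee}$. So it is enough to continue $G_z$ with such a bound.

By \eqref{variance}, we can write $1/\lambda(t)=1+w(t)^2$, where $w$ is odd, holomorphic near $0$ and real on the real axis, with $w'(0)>0$. Choose $w_0>0$ so small that the inverse function $t(w)$ is holomorphic near the disc $\{|w|\leq w_0\}$, with values in the domain of $\Pi_t$ and with $|t(w)|<\ee/2$. Let $t_0=t(w_0)$.

By Lemma \ref{Lem-Fourier}, the contribution of $|t|\geq t_0$ to $G_z(u)$ is holomorphic in a disc of radius larger than $1$, uniformly in $u$. The same holds for the contribution of $I-\Pi_t$ on $|t|\leq t_0$. Since $1-z\lambda(t)=\lambda(t)(w^2+\zeta^2)$, the remaining part is
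\begin{align*}
\int_{-w_0}^{w_0}\frac{B(w,z,u)}{w^2+\zeta^2}\,dw,\qquad
B(w,z,u)=\frac{t'(w)}{2\pi}e^{-\ii t(w)u}z^{3m}\lambda(t(w))^{3m-1}\Pi_{t(w)} .
\end{align*}
It is holomorphic for $z\notin[1,\infty)$, which proves the first assertion.

For small $\zeta$, we move the segment to the upper half-circle $\Gamma$ from $-w_0$ to $w_0$. The contour crosses the pole $w=\ii\zeta$, and the integral becomes
\begin{align*}
\frac\pi\zeta B(\ii\zeta,1-\zeta^2,u)+\int_\Gamma\frac{B(w,1-\zeta^2,u)}{w^2+\zeta^2}\,dw .
\end{align*}
This is meromorphic in $|\zeta|<w_0$, and $\|B\|\leq ce^{\ee|u|/2}$. The residue at $0$ is a non-zero multiple of $\Pi_0$ that does not depend on $u$. The corresponding operator on $\scr B_\ee$ has rank one.
\end{proof}

\subsection{The resolvent of the killed walk}

\begin{proof}[Proof of Proposition \ref{Prop-killed}]
Set $R_K(z)=\sum_{n\geq0}z^nK_n$ and, for $s\leq0$, let $\tau=\min\{n:s+S_n>0\}$.

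\emph{Step 1: $R_K$ is bounded on the open unit disc.}
For small $\ee>0$, the operator $\widehat Q_{-\ii\ee}$ has a real eigenfunction $h_\ee$ close to $1$, with eigenvalue $\lambda_\ee=\lambda(-\ii\ee)>1$. The function $U(x,s)=e^{\ee s}h_\ee(x)$ satisfies $QU=\lambda_\ee U$. Hence, for $s\leq0$ and $N\geq1$,
\begin{align}\label{green}
(\lambda_\ee-1)\sum_{n<N}K_nU(x,s)=\bb Q_x\big(U(X_{\tau\wedge N},s+S_{\tau\wedge N})\big)-U(x,s)\leq c,
\end{align}
because $s+S_{\tau\wedge N}\leq c_0$. Thus $R_K(z):\scr B_\ee\to\scr B_0$ is bounded uniformly in $|z|<1$.

\emph{Step 2: continuation of $R_K$.}
Let $\chi$ and $\chi_-$ be the multiplications by the indicator functions of $\bb Y\times(0,c_0]$ and $\bb Y\times(-\infty,0]$. A walk that starts in the second set can leave it only by entering the first. For $|z|<1$, both $I-zQ$ and its compression to the range of $I-\chi$ are invertible on bounded functions. By the Schur complement formula, $T(z)=\chi R(z)\chi$ is invertible on the bounded functions on $\bb Y\times(0,c_0]$, and
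\begin{align}\label{schur}
R_K(z)=\chi_-\big[R(z)-R(z)\chi\,T(z)^{-1}\chi R(z)\big]\chi_- .
\end{align}

A product of two operators with bounded densities on a space of finite measure is compact on the bounded functions. Indeed, one factor is Hilbert--Schmidt on $L^2$, and the other maps $L^2$ continuously to the bounded functions. By \textbf{H1}, this has two consequences. First, $\chi Q^n\chi$ is compact for $n\geq2m$. Second, any product of $2m$ operators $\chi Q^n\chi$ with $n\geq1$ is compact, since a product of $m$ of them is dominated by some $Q^{n'}$ with $n'\geq m$.

Modulo compact operators, $T(z)$ therefore equals $I+\sum_{1\leq n<2m}z^n\chi Q^n\chi$, and the sum is nilpotent. This identity persists under the continuations of Lemma \ref{Lem-free}. So the continued operators $T(z)$ are Fredholm, and so is the regular part of $T$ at $\zeta=0$.

We apply the meromorphic Fredholm theorem \cite{GS71}: on a connected open set, a meromorphic family with Fredholm regular parts and polar parts of finite rank has a meromorphic inverse, provided it is invertible at one point. By \eqref{schur}, $R_K$ is meromorphic in $z$ near every point of the unit circle other than $1$, and meromorphic in $\zeta$ near $0$. By Step 1, none of these points is a pole.

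\emph{Step 3: the expansion.}
Write $R_K=\sum_{k\geq0}A_k\zeta^k$ near $z=1$. The function $R_K-A_1\zeta-A_3\zeta^3-A_5\zeta^5$ is of class $C^3$ on the closed unit disc, so its Taylor coefficients are $O(n^{-3})$. The binomial series for $\zeta$, $\zeta^3$ and $\zeta^5$ now give the expansion, with $K_\infty=-A_1/(2\sqrt\pi)$.

\emph{Step 4: positivity.}
Since $\lambda'(0)=0$, the function $y(x)=\bb Q_x(S_1)$ has stationary mean zero. So $\vartheta=\sum_{k\geq0}\widehat Q_0^ky$ is bounded, and $\mathcal M_n=S_n+\vartheta(X_n)-\vartheta(X_0)$ is a centered martingale with bounded increments. Let $s_0=1+2\|\vartheta\|_\infty$ and $s<-s_0$.

On $\{\tau=\infty\}$ the martingale is bounded above. It therefore converges almost surely on this event, and $S_n$ is bounded there. By \eqref{green}, this forces $\bb Q_x(\tau=\infty)=0$. Since $\mathcal M_\tau>0$, the optional stopping theorem shows that $\tau$ has infinite mean.

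On the other hand, $\bb Q_x(\tau=n+1)\leq K_n\varphi_0(x,s)$. If $K_\infty\varphi_0(x,s)$ were zero, this probability would be $O(n^{-5/2})$ and the mean would be finite. As $K_\infty\varphi_0\geq0$, the proof is complete.
\end{proof}

\section{Finite-size approximation and the proof of Theorem \ref{Thm-abstract}}\label{sec-finite}

We write $\theta=\theta^-(\omega^-)\theta^+(X_n,\omega^+)$ and assume throughout that $n\geq2m$.

\subsection{Introduction of a barrier}
Let $N\geq1$ be an integer and $0<\ee<\min\{1,q-1\}$. Since $Z_n\geq e^{M_n}$, inequality \eqref{ballot} gives
\begin{align}\label{truncation}
n^{3/2}\bb Q\big(e^{S_n}Z_n^{-q};M_n>N\big)
&\leq\sum_{l\geq N}e^{-ql+l+1}\,n^{3/2}\bb Q\big(e^{S_n-l-1};M_n\leq l+1\big)\notag\\
&\leq ce^{-(q-1-\ee)N}.
\end{align}
Consider the measures
\begin{align*}
d\bb M_n=n^{3/2}e^{S_n}\one_{\{M_n\leq N\}}\,d\bb Q .
\end{align*}
By \eqref{truncation}, the existence of the limit will follow if $\bb M_n(\theta Z_n^{-q})$ has a finite limit for each fixed $N$. From now on, constants may depend on $N$. By \eqref{ballot}, the total mass of $\bb M_n$ is bounded in $n$.

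\subsection{Control of the approximation error}

\begin{lemma}\label{Lem-error}
For $0\leq p<n/2$, we have $\bb M_n(\mathcal E_{n,p}^{1/2})\leq c(p+1)^{-1/2}$.
\end{lemma}

\begin{proof}
Take $\ee=\min\{1/4,\beta/(2c_0)\}$ and $k\leq l\leq n$. By the Markov property and \eqref{ballot},
\begin{align*}
\bb Q\big(e^{S_n};M_n\leq N\,\big|\,\scr F_l\big)\leq c\,(n-l+1)^{-3/2}e^{-\ee S_l}\one_{\{M_l\leq N\}} .
\end{align*}
We have $e^{-\ee S_l}\leq e^{-\ee S_k}e^{\beta(l-k)/2}$. We condition on $\scr F_k$ and use \textbf{A1}. Then we apply \eqref{ballot} to $e^{(1/2-\ee)S_k}$. This gives
\begin{align}\label{pair}
\bb M_n\big((e^{S_k}Y_{k,l})^{1/2}\big)\leq c\,n^{3/2}(k+1)^{-3/2}e^{-\beta(l-k)/2}(n-l+1)^{-3/2}.
\end{align}
For a pair $(k,l)$ occurring in $\mathcal E_{n,p}$, the integer $j=\max\{k,p\}$ belongs to $[k,l]\cap[p,n-p]$. Moreover,
\begin{align*}
j+1\leq(k+1)(1+j-k),\qquad n-j+1\leq(n-l+1)(1+l-j).
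\end{align*}
So the sum of \eqref{pair} over the pairs with a given $j$ is at most $cn^{3/2}(j+1)^{-3/2}(n-j+1)^{-3/2}$. We sum over $j\in[p,n-p]$ and use the subadditivity of the square root.
\end{proof}

\begin{lemma}\label{Lem-approx}
We have
\begin{align*}
\lim_{p\to\infty}\limsup_{n\to\infty}\bb M_n\big(|Z_n^{-q}-Z_{n,p}^{-q}|\big)=0,\qquad
\lim_{B\to\infty}\sup_n\bb M_n(Z_n>B)=0 .
\end{align*}
\end{lemma}

\begin{proof}
Conditioning on $\omega^-$ and using \eqref{ballot}, we get $\bb M_n(D^->B)\leq c\,\bb Q(D^->B)$. Next, we use \eqref{ballot} for the first $n-m$ steps and the bounded density for the last $m$ steps. This gives
\begin{align*}
\bb M_n\big(D^+(X_n,\omega^+)>B\big)\leq c\int_{\bb Y}\bb Q\big(D^+(x,\omega^+)>B\big)dx .
\end{align*}
Hence $\eta(B):=\sup_n\bb M_n(D^-D^+>B)$ tends to zero as $B\to\infty$.

For $p\geq1$, both $Z_n$ and $Z_{n,p}$ are at least $1$. Therefore
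\begin{align*}
|Z_n^{-q}-Z_{n,p}^{-q}|\leq\min\{1,q|Z_n-Z_{n,p}|\}\leq(q|Z_n-Z_{n,p}|)^{1/2}.
\end{align*}
By \eqref{A2} and Lemma \ref{Lem-error},
\begin{align*}
\bb M_n\big(|Z_n^{-q}-Z_{n,p}^{-q}|\big)\leq\eta(B)+cB^{1/2}(p+1)^{-1/2}.
\end{align*}
Letting $p\to\infty$ and then $B\to\infty$ proves the first assertion. The case $p=0$ of \eqref{A2} and of Lemma \ref{Lem-error} gives $\bb M_n(Z_n>B^2)\leq\eta(B)+cB^{-1/2}$, which proves the second.
\end{proof}

\subsection{Existence and positivity of the limit}

\begin{proof}[Proof of Theorem \ref{Thm-abstract}]
Fix $p\geq1$. For $z\geq1$, define
\begin{align*}
\varphi_z(x,s)=\bb Q_x\bigg(\frac{\theta^+(X_p,\omega^+)\,e^{N+s+S_p}}{\big(z^2+e^{2(N+s)}Z_p^+(x,g_1,\ldots,g_p,\omega^+)^2\big)^{q/2}};\ s+M_p\leq0\bigg).
\end{align*}
These functions form a bounded subset of $\scr B_1$. For $n>2p$, the Markov property at times $p$ and $n-p$ gives
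\begin{align*}
\bb M_n\big(\theta Z_{n,p}^{-q}\big)
=\bb Q\Big(\theta^-\,n^{3/2}\big(K_{n-2p}\,\varphi_{Z_p^-}\big)(X_p,S_p-N);\ M_p\leq N\Big).
\end{align*}
The variable $S_p$ is bounded. By the norm convergence in Proposition \ref{Prop-killed}, the right-hand side has a finite limit as $n\to\infty$. By Lemma \ref{Lem-approx}, the sequence $\bb M_n(\theta Z_n^{-q})$ is then a Cauchy sequence. Together with \eqref{truncation}, this proves the existence of the limit.

For the positivity, let $k$ be as in \eqref{nondegenerate}. Choose an integer $N_0>s_0$ and set $N=N_0+kc_0$. Consider the paths with $M_{n-k}\leq N_0$ and $S_{n-k}\geq N_0-c_0$. They satisfy $M_n\leq N$ and $S_n\geq N_0-(k+1)c_0$. By the Markov property at time $n-k$ and \eqref{nondegenerate},
\begin{align*}
\bb M_n(\theta)\geq c\,\bb Q\big(\theta^-\,n^{3/2}K_{n-k}\varphi_0(X_0,-N_0)\big).
\end{align*}
By Proposition \ref{Prop-killed}, the right-hand side converges to some $c_1>0$. By Lemma \ref{Lem-approx}, there is $B$ such that $\bb M_n(\theta;Z_n>B)\leq c_1/2$ for all $n$. Hence
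\begin{align*}
\liminf_{n\to\infty}n^{3/2}\,\bb Q\big(\theta e^{S_n}Z_n^{-q}\big)
\geq\liminf_{n\to\infty}\bb M_n\big(\theta Z_n^{-q}\big)\geq\frac{c_1}{2B^q}>0 .
\end{align*}
This completes the proof.
\end{proof}

\end{document}
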